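\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem*{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\inner[1]{\langle #1\rangle}
\newcommand\tO{\widetilde{O}}
\DeclareMathOperator{\diag}{diag}
\title{Learning Deep Random Networks using\\ Overcomplete 3rd Order Tensor Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Tensor methods give provable algorithms for models with one hidden layer. We extend them to fully connected networks of any constant depth. Consider a network on $n$ Gaussian inputs with hidden layers of width $\Theta(n)$, independent Gaussian weights, one output, and a smooth odd activation such as $\tanh$. We give a polynomial time algorithm that uses only random examples and recovers every weight matrix with relative error $n^{-\Omega(1)}$. The recovered network also predicts the output with error $n^{-\Omega(1)}$. The best previous guarantee for random networks needs quasi-polynomial time for this accuracy and does not recover the weights.

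The reason is that depth turns into overcompleteness. We prove that the third moment of the network is close to a tensor with one rank-1 term for each hidden unit of each layer. We then give a decomposition algorithm that tolerates the approximation error, which is too large for the usual spectral norm guarantees.
\end{abstract}

\section{Introduction}

The method of moments learns a model by writing a moment tensor as a sum of rank-1 terms, one for each hidden unit, and then decomposing that tensor \cite{AGH14}. When a 3rd order tensor in dimension $n$ has more than $n$ terms it is called overcomplete. For random components, \cite{AGJ14} handled rank $O(n)$, and Ge and Ma \cite{GM15} reached rank $n^{3/2}/\mathrm{polylog}\,n$ in quasi-polynomial time. Polynomial time algorithms followed \cite{HSSS16,MSS16,DdL22}. There is now evidence that the exponent $3/2$ is optimal \cite{Wei23}, and there are subexponential algorithms above it \cite{JMX26}.

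These algorithms were developed for the sake of learning, and there the main restriction is depth. Tensor methods learn networks with one hidden layer \cite{JSA15,ZSJ17,GLM18}. With two hidden ReLU layers, learning is already cryptographically hard in the worst case, even for Gaussian inputs \cite{CGKM22}. Positive results for deeper models need sparse generative models \cite{ABGM14}, very few hidden units \cite{CKM21}, or special hierarchical targets \cite{AL23,NDL23}. This leaves a basic question: can a dense, wide, deep network with \emph{random} weights be recovered efficiently from examples?

The closest result is due to Daniely, Srebro and Vardi \cite{DSV23}. They approximate a random network of constant depth by a polynomial and learn it to error $\epsilon$ in time $n^{\mathrm{poly}(1/\epsilon)}$, or $n^{\mathrm{polylog}(1/\epsilon)}$ for some sigmoid-like and ReLU-like activations. They allow more activations and input distributions than we do. Their running time is polynomial only for constant $\epsilon$, and their output does not identify the hidden units. Fefferman \cite{Fef94} showed that generic $\tanh$ networks are determined by the functions they compute. Fiedler, Fornasier, Klock and Rauchensteiner \cite{FFKR23} observed that Hessians at chosen points carry rank-1 ``entangled weights'' from all layers, and built a query-based recovery procedure with partial guarantees.

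This paper answers the question for smooth odd activations. A single third moment exposes the units of all layers at once. The resulting tensor is overcomplete even if no layer is wider than the input, so the regime opened by \cite{AGJ14,GM15} is the one that deep networks require.

\subsection{Our Results}

Fix a depth $L$ and a constant $K$. Let $n_0=n$ and let the widths $n_1,\dots,n_L$ lie in $[n/K,Kn]$. The distribution $\mathcal{N}$ is over networks
$$
f(x)=\inner{a,h_L},\qquad h_\ell=\sigma(W_\ell h_{\ell-1}),\qquad h_0=x,
$$
where $W_\ell\in\R^{n_\ell\times n_{\ell-1}}$ has independent $N(0,1/n_{\ell-1})$ entries and $a\sim N(0,I/n_L)$. The algorithm knows $\sigma$ and the widths.

Let $\xi\sim N(0,1)$, $q_1=1$ and $q_{\ell+1}=\E\,\sigma(\sqrt{q_\ell}\,\xi)^2$. We call $\sigma$ \emph{admissible} if it is odd, has three bounded continuous derivatives, and for all $\ell\le L$
$$
\E[\sigma(\sqrt{q_\ell}\,\xi)\,\xi]\neq0,\qquad \E[\sigma(\sqrt{q_\ell}\,\xi)(\xi^3-3\xi)]\neq0 .
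$$
The two conditions hold whenever $\sigma'$ is positive and strictly decreasing in $|t|$, since integration by parts turns them into $\E\sigma'\ne0$ and $\mathrm{Cov}(\sigma',\xi^2)\neq0$. So $\tanh$, $\mathrm{erf}$ and $\arctan$ are admissible, with any gain.

Permuting the units of a layer does not change $f$. Neither does negating all weights into and out of a unit.

\begin{definition}[$\epsilon$-close]
A network $(\hat W_\ell,\hat a)$ is $\epsilon$-close to $(W_\ell,a)$ if, after such permutations and sign changes, $\|\hat W_\ell-W_\ell\|_F^2\le\epsilon\|W_\ell\|_F^2$ for all $\ell$ and $\|\hat a-a\|^2\le\epsilon\|a\|^2$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\sigma$ be admissible and $f\sim\mathcal N$. There is a polynomial time algorithm that takes $n^6$ examples $(x,f(x))$ with $x\sim N(0,I_n)$ and, with probability $1-O(n^{-1/20})$, returns a network $\hat f$ of the same architecture such that
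\begin{enumerate}
\item $\hat f$ is $n^{-c}$-close to $f$, and
\item $\E_x(\hat f(x)-f(x))^2\le n^{-c}$.
\end{enumerate}
Here $c>0$ is an absolute constant. The same holds if the labels carry independent centered noise of bounded variance.
\end{theorem}

To our knowledge this is the first polynomial time algorithm that recovers a dense random network with two or more wide hidden layers from random examples. It rests on two statements. The first is structural.

\begin{theorem}[informal, see Theorem~\ref{thm:moments}]
Up to relative Frobenius error $n^{-\Omega(1)}$, the third Hermite moment of $f\sim\mathcal N$ is a weighted sum of the cubes of the rows of $W_1,\ W_2W_1,\ \dots,\ W_L\cdots W_1$.
\end{theorem}

Our bound on this error is far larger than any single term, and we know nothing about its structure. The second statement deals with such errors.

\begin{theorem}[informal, see Theorem~\ref{thm:decomp}]
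A weighted sum of cubes of $O(n)$ incoherent vectors with bounded frame constant can be approximately decomposed in polynomial time under arbitrary noise of relative Frobenius norm $n^{-\Omega(1)}$, provided that few weights are very small and none is very large.
\end{theorem}

The result has limits. It does not cover ReLU or biases. The exponent of the running time depends on $L$, $K$ and $\sigma$. The accuracy is a fixed inverse polynomial; the proof gives $c=1/2000$, which we have not optimized. It does not change the $n^{3/2}$ threshold for decomposition itself.

\paragraph{Organization} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:idea} computes the moments of a deep network. Section~\ref{sec:decomp} gives the decomposition algorithm, and Section~\ref{sec:learn} turns its output into a network. Proofs that are only sketched there are given in full in the appendix.

\section{Preliminaries}\label{sec:prelim}

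\paragraph{Notations} We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, and $\circ$ for the entrywise product. Constants in $O(\cdot)$ may depend on $L,K,\sigma$ and on the constant $B$ below, and $\tO$ also hides powers of $\log n$. We assume $n$ is large. High probability means $1-n^{-\omega(1)}$. We treat eigenvectors and semidefinite programs as exactly computable. The following parameters are used throughout:
$$
\theta=n^{-1/100},\qquad \eta=\theta^{1/4},\qquad \epsilon=n^{-1/500}.
$$
Note that $\tO(\eta)\le\epsilon$.

\paragraph{Tensors} For a symmetric 3rd order tensor $T$, let $T(x)$ be the matrix $T(x,\cdot,\cdot)$. Let $\mathcal C(r)$ be the convex set of symmetric tensors whose $n^2\times n$ unfolding has spectral norm at most $r$. Projecting onto $\mathcal C(r)$ does not increase the Frobenius distance to any member of $\mathcal C(r)$.

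If $U$ has columns $u_p$, then $U^{\odot k}$ has columns $u_p^{\otimes k}$. We often use the following consequence of Schur's product theorem:
\begin{equation}\label{eq:frame}
\text{if }\|y_p\|\le r\text{ for all }p,\text{ then the matrix with columns }u_p\otimes y_p\text{ has norm at most }r\|U\| .
\end{equation}

\paragraph{Hermite Expansions} Let $H_j$ be the orthonormal Hermite polynomials, and let $\mathrm{He}_j(x)$ be the Hermite tensor with leading term $x^{\otimes j}$. For a function $F$ on Gaussian space put $M_j(F)=\E[F(x)\mathrm{He}_j(x)]/\sqrt{j!}$. If $x,x'$ are standard Gaussian vectors with correlation $\rho$, then
\begin{equation}\label{eq:stab}
\E F(x)F(x')=\sum_j\rho^j\|M_j(F)\|_F^2 .
\end{equation}
If $F$ is a polynomial of degree at most $j$, then $M_j(F)$ is $\sqrt{j!}$ times the symmetric tensor of its degree $j$ part. In particular, for all $u,v$,
\begin{equation}\label{eq:top}
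M_j\big(H_j(\inner{u,x})\big)=u^{\otimes j},\qquad M_5\big(H_2(\inner{u,x})H_3(\inner{v,x})\big)=[u^2v^3]/\sqrt{10},
\end{equation}
where $[u^2v^3]$ is the sum of the ten tensor products of two copies of $u$ and three copies of $v$.

\paragraph{Networks} Put $\phi_\ell(t)=\sigma(\sqrt{q_\ell}\,t)/\sqrt{q_{\ell+1}}$, so that $\E\phi_\ell(\xi)^2=1$. After dividing the labels by $\sqrt{q_{L+1}}$ the network becomes
$$
f=\inner{a,g_L},\qquad g_\ell=\phi_\ell(z_\ell),\qquad z_\ell=W_\ell g_{\ell-1},\qquad g_0=x,
$$
with the same weights. We use this form from now on. Write $\phi_\ell=\alpha_\ell H_1+\beta_\ell H_3+\delta_\ell H_5+\cdots$. Admissibility says $\alpha_\ell,\beta_\ell\ne0$. With $A_\ell=\alpha_1\cdots\alpha_\ell$ and $A_0=1$, define the known constants
$$
\gamma_\ell=\beta_\ell A_{\ell-1}^3A_L/A_\ell\neq0,\qquad \gamma'_\ell=\delta_\ell A_{\ell-1}^5A_L/A_\ell .
$$

\section{Relating Deep Networks and Overcomplete Tensors}\label{sec:idea}

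Define the products
$$
V_{\ell,k}=W_\ell\cdots W_{k+1},\qquad U_\ell=V_{\ell,0},\qquad b_\ell=V_{L,\ell}^Ta ,
$$
with $V_{\ell,\ell}=I$. Index the $m=n_1+\dots+n_L$ hidden units by pairs $p=(\ell,i)$. Let $u_p\in\R^n$ be row $i$ of $U_\ell$, let $U$ be the matrix with columns $u_p$, and let $G=U^TU$.

Suppose we expand each $\phi_\ell$ in Hermite polynomials and pretend that degrees simply multiply under composition. An odd activation has no quadratic term. So the only way to reach degree 3 is to use the cubic term in exactly one layer and the linear term in all others.

\begin{observation}
Unit $p=(\ell,i)$ should contribute $\gamma_\ell b_{\ell,i}H_3(\inner{u_p,x})$ to the degree 3 part of $f$, and there should be no other contribution. At degree 5, the cubic term can be used in two layers, and these terms should reveal the weights between the layers.
\end{observation}

To state this precisely, let $T_j=\sqrt n\,M_j(f)$. For $p=(\ell,i)$ and $q=(k,j)$ put
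$$
\lambda_p=\sqrt n\,\gamma_\ell b_{\ell,i},\qquad \nu_p=\sqrt n\,\gamma'_\ell b_{\ell,i},\qquad
S_{pq}=\begin{cases}\sqrt{3/10}\,(\gamma_k/A_L)\,\lambda_p\,(V_{\ell,k})_{ij}&\text{if }k<\ell,\\0&\text{otherwise,}\end{cases}
$$
$$
T_3^*=\sum_p\lambda_pu_p^{\otimes3},\qquad T_5^*=\sum_p\nu_pu_p^{\otimes5}+\sum_{p,q}S_{pq}[u_p^2u_q^3].
$$
The squared Frobenius norm of $T_3^*$ is typically of order $n$.

\begin{theorem}\label{thm:moments}
For $f\sim\mathcal N$ we have $\E\|T_3-T_3^*\|_F^2=O(n^{4/5})$ and $\E\|T_5-T_5^*\|_F^2=O(n^{6/7})$.
\end{theorem}

The linear analogue of this statement is the deep Gaussian equivalence studied in \cite{CKZ23}. Our proof does not expand the composition.

\begin{proof}(Sketch)
Each predicted term is itself a network with the weights $W_\ell$ and polynomial activations. Subtract the predicted terms of degree at most $j$ from $f$ and call the difference $D$. The correlation $\E D(x)D(x')$ involves only inner products between networks that share their weights. These follow the usual kernel recursion \cite{DFS16,Yan19} up to $O(n^{-1/2})$, and all terms up to $\rho^j$ cancel. The series \eqref{eq:stab} has nonnegative coefficients, so evaluating it at one small $\rho$ bounds $M_j(D)$.
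\end{proof}

The full proof is in Appendix~\ref{app:moments}. The same recursion identifies the average gradient of $f$ at each layer. Let $r_\ell(x)=\partial f/\partial z_\ell\in\R^{n_\ell}$.

\begin{lemma}\label{lem:grad}
For every $\ell\ge1$, $\ \E\,\|\E_xr_\ell(x)-(A_L/A_{\ell-1})b_\ell\|^2=O(n^{-1/2})$.
\end{lemma}

Components from different layers are dependent, but they have the geometry we need. The last item below will tell us which layer a component came from.

\begin{lemma}\label{lem:geom}
With high probability the following hold.
\begin{enumerate}
\item[(a)] $\|W_\ell\|$, $\|U\|$ and $\|b_\ell\|$ are $O(1)$, $\|W_\ell\|_F^2=\Theta(n)$ and $\|a\|=\Theta(1)$.
\item[(b)] All entries of $G-I$, and of $V_{\ell,k}$ for $k<\ell$, are $\tO(n^{-1/2})$.
\item[(c)] $|\lambda_p|,|\nu_p|\le\frac12\log n$. For each $t\ge n^{-1/2}$, only $O(tn)$ units have $|\lambda_p|\le t$.
\item[(d)] If $p$ is in layer $\ell$ then $\sum_qG_{pq}^2=\tau_\ell\pm\tO(n^{-1/2})$, where $\tau_\ell=\sum_{k=1}^Ln_k\sum_{j=0}^{\min(k,\ell)}1/n_j$. Moreover $\tau_\ell-\tau_{\ell-1}\ge1$.
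\end{enumerate}
\end{lemma}

\section{Decomposition under Frobenius Noise}\label{sec:decomp}

This section is deterministic apart from the coins of the algorithm. Its $u_p$ are arbitrary unit vectors.

\begin{algorithm}[h]\caption{Robust Overcomplete Decomposition}\label{alg:decomp}
\begin{algorithmic}[1]
\REQUIRE A tensor $T$, the number of terms $m$, a constant $B$. Put $\zeta=\eta\log n$.
\STATE Replace $T$ by its projection onto $\mathcal C(B\log n)$.
\STATE Let $M=\sum_lT(e_l)\otimes T(e_l)$ and $\psi(t)=\max(t,\theta^2)^{-1/2}$. Multiply the $n^2\times n$ unfolding of $T$ by $\psi(M)$, and let $Z$ be the projection of the result onto $\mathcal C(B)$.
\STATE Repeat $n^{O(B^4)}$ times: draw $g\sim N(0,I)$, let $x$ be the top eigenvector of $Z(g)$, and apply $x\leftarrow Z(x,x,\cdot)/\|Z(x,x,\cdot)\|$ for $\lceil\log_2n\rceil$ steps. Accept $x$ if $\|Z(x)-xx^T\|\le\zeta$.
\STATE Let $X$ be a maximal set of accepted vectors with pairwise inner products at most $1/2$.
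\STATE Maximize $\sum_{x\in X}\omega_x$ over $\omega_x\in[0,1]$ and $y_x\in\R^n$ subject to
$$\|y_x-\omega_xx\|\le4\zeta\omega_x,\qquad \sum_{x:\,\omega_x>0}y_xy_x^T/\omega_x\preceq BI .$$
\STATE List the vectors $y_x/\omega_x$ with $\omega_x\ge1/2$. Truncate the list, or pad it with zeros, to length $m$.
\RETURN the listed vectors $\hat u_p$ and the weights $\hat\lambda_p=T(\hat u_p,\hat u_p,\hat u_p)$.
\end{algorithmic}
\end{algorithm}

Step 5 is a semidefinite program, by a Schur complement.

\begin{theorem}\label{thm:decomp}
Let $u_1,\dots,u_m\in\R^n$ be unit vectors with $\sum_pu_pu_p^T\preceq BI$ and $|\inner{u_p,u_q}|\le\theta^4$ for $p\neq q$. Suppose that $|\lambda_p|\le\log n$ for all $p$, and that $|\lambda_p|<\theta$ for at most $B\theta n$ indices. Let $v_p=\pm u_p$ have the sign of $\lambda_p$. If
$$\Big\|T-\sum_p\lambda_pu_p^{\otimes3}\Big\|_F^2\le\theta^8n,$$
then with high probability the output of Algorithm~\ref{alg:decomp} can be ordered so that
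$$
\sum_p\|\hat u_p-v_p\|^2+\sum_p(\hat\lambda_p-|\lambda_p|)^2=\tO(\eta^2n).
$$
Further, $\sum_p\hat u_p\hat u_p^T\preceq2BI$, $\|\hat u_p\|\le2$ and $|\hat\lambda_p|=\tO(1)$.
\end{theorem}

The matrix $M$ is the unfolding introduced by Ge and Ma \cite{GM15} to certify the injective norm. We use it instead to equalize the weights, in the spirit of the whitening in \cite{HSS19}. This matters because a random contraction favors one component only by a logarithmic factor, while our weights range over a polynomial factor.

\begin{lemma}\label{lem:flat}
The tensor $Z$ of Step 2 satisfies $\|Z-\sum_pv_p^{\otimes3}\|_F^2=O(\theta n)$.
\end{lemma}

Step 3 is the Gaussian rounding of \cite{MSS16}. The idea of clipping unfoldings so that this rounding survives Frobenius noise comes from Schramm and Steurer \cite{SS17}, who used it for orthogonal components. Call $p$ \emph{good} if the noise $E'=Z-\sum_qv_q^{\otimes3}$ has $\|E'(v_p)\|_F\le\eta$.

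\begin{lemma}\label{lem:round}
All but $O(\eta^2n)$ indices are good. With high probability, Step 3 accepts a vector within $O(\eta)$ of $v_p$ for every good $p$.
\end{lemma}

The noise can also create false components, and it can push many estimates in one common direction. Step 5 repairs both defects. The details are in Appendix~\ref{app:decomp}.

\section{Polynomial Time Algorithm for Learning the Network}\label{sec:learn}

Let $B$ be a constant that is large in terms of $L,K,\sigma$, and put $c_\ell=\sqrt{3/10}\,\gamma_{\ell-1}/A_L$ for $\ell\ge2$. Write $\lambda^{(\ell)}$ for the part of $\lambda$ in layer $\ell$. The block of $S$ with rows in layer $\ell$ and columns in layer $\ell-1$ is $c_\ell\diag(\lambda^{(\ell)})W_\ell$.

\begin{algorithm}[h]\caption{Learning a Deep Random Network}\label{alg:learn}
\begin{algorithmic}[1]
\REQUIRE $n^6$ examples.
\STATE Estimate $T_3$, $T_5$ and $\E[f(x)x]/A_L$ by empirical means $\hat T_3$, $\hat T_5$ and $\hat b_0$.
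\STATE Run Algorithm~\ref{alg:decomp} on $\hat T_3$ to get $(\hat u_p,\hat\lambda_p)$.
\STATE Sort the units by $\sum_q\inner{\hat u_p,\hat u_q}^2$. Assign the lowest $n_1$ to layer 1, the next $n_2$ to layer 2, and so on. Put $\hat b_\ell=\hat\lambda^{(\ell)}/(\sqrt n\,\gamma_\ell)$, and let $\hat U_1$ have the $\hat u_p$ of layer 1 as rows.
\STATE For $\ell\ge2$, let $\hat R_\ell$ have entries $\hat T_5(\hat u_p,\hat u_p,\hat u_q,\hat u_q,\hat u_q)$ for $p$ in layer $\ell$ and $q$ in layer $\ell-1$.
\STATE For each $\ell$, find $\hat W_\ell$ with $\|\hat W_\ell\|\le B$, $\ \|\hat W_\ell^T\hat b_\ell-\hat b_{\ell-1}\|\le\epsilon$, and
$$\|\hat W_1-\hat U_1\|_F\le\epsilon\sqrt n\ \ (\ell=1),\qquad \|c_\ell\diag(\hat\lambda^{(\ell)})\hat W_\ell-\hat R_\ell\|_F\le\epsilon\sqrt n\ \ (\ell\ge2).$$
\RETURN $\hat W_1,\dots,\hat W_L$ and $\hat a=\hat b_L$.
\end{algorithmic}
\end{algorithm}

The first lemma says that the third moment finds the units and their layers, and that the fifth moment finds the connections.

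\begin{lemma}\label{lem:weights}
With probability $1-O(n^{-1/20})$, Step 5 is feasible. After permutations and sign changes, every solution has $\|\hat a-a\|\le\epsilon$, and $\Delta_\ell=\hat W_\ell-W_\ell$ satisfies
\begin{equation}\label{eq:close}
\|\Delta_\ell\|=O(1),\qquad \|\Delta_\ell\|_F^2=O(\epsilon^{1/2}n),\qquad \|\Delta_\ell^Tb_\ell\|=O(\epsilon).
\end{equation}
\end{lemma}

A small relative Frobenius error does not by itself give good predictions. A single rank-1 error of norm 1 can change $f$ by a constant. The next lemma shows that the only dangerous direction in layer $\ell$ is $b_\ell$. This is why Step 5 has the constraint involving $\hat b_\ell$.

\begin{lemma}\label{lem:predict}
With probability $1-O(n^{-1/4})$ over $f\sim\mathcal N$, every network with $\|\hat a-a\|\le\epsilon$ that satisfies \eqref{eq:close} has $\E_x(\hat f-f)^2=\tO(\epsilon^{1/2})$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:learn}.

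\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every step of Algorithm~\ref{alg:learn} takes polynomial time. Since $\epsilon^{1/2}=n^{-1/1000}$, Lemma~\ref{lem:weights} and Lemma~\ref{lem:geom}(a) give the first claim with $c=1/2000$. Lemma~\ref{lem:predict} gives the second.
\end{proof}

\section{Conclusion}

We showed that random networks of any constant depth with smooth odd activations can be learned properly, and their weights recovered, in polynomial time. Up to a small error, the third moment places all hidden units in one overcomplete tensor, whatever their depth.

Three questions remain. For ReLU the quadratic Hermite coefficient does not vanish, so the third moment should contain further terms that the decomposition must handle. It would also be useful to know whether local search can refine our output to arbitrary accuracy. Finally, the rank of the tensor is the total number of hidden units, which suggests asking whether networks with nearly $n^{3/2}$ units can be learned in the same way.

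\appendix

\section{Omitted Proofs in Section~\ref{sec:idea}}\label{app:moments}

\subsection{The Kernel Recursion}

We need a quantitative form of the recursion in \cite{DFS16,Yan19} for several vectors that pass through the same weights. We call these vectors \emph{streams}, and store them as the columns of a matrix.

\begin{lemma}\label{lem:streams}
Fix $k$. Let $Y_0\in\R^{n\times k}$ have independent $N(0,\Sigma_0)$ rows, independent of the weights, with $\|\Sigma_0\|=O(1)$. Let $Y_\ell=\Phi_\ell(W_\ell Y_{\ell-1},w_\ell)$. Here $w_\ell\sim N(0,I_{n_\ell})$ is fresh, and $\Phi_\ell:\R^{k+1}\to\R^k$ is a fixed $C^2$ function, applied to each row, whose derivatives of order at most 2 grow polynomially. Define
$$\Sigma_\ell=\Psi_\ell(\Sigma_{\ell-1}),\qquad \Psi_\ell(\Sigma)=\E\,\Phi_\ell(y,\xi)\Phi_\ell(y,\xi)^T,$$
where $y\sim N(0,\Sigma)$ and $\xi\sim N(0,1)$ are independent. Then $\E\|Y_L^TY_L/n_L-\Sigma_L\|=O(n^{-1/2})$.
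\end{lemma}

\begin{proof}
Let $\hat\Sigma_\ell=Y_\ell^TY_\ell/n_\ell$. We show by induction that every $L^s$ norm of $\|\hat\Sigma_\ell-\Sigma_\ell\|$ is $O_s(n^{-1/2})$. This is clear for $\ell=0$.

Given $Y_{\ell-1}$, the rows of $W_\ell Y_{\ell-1}$ are independent $N(0,\hat\Sigma_{\ell-1})$. So $\hat\Sigma_\ell$ is an average of $n_\ell$ independent terms with mean $\Psi_\ell(\hat\Sigma_{\ell-1})$. By the Marcinkiewicz--Zygmund inequality, its conditional $L^s$ deviation is $O_s(n^{-1/2})(1+\|\hat\Sigma_{\ell-1}\|)^{O(1)}$.

For a $C^2$ function $F$ with polynomially growing derivatives, the derivative of $\E_{y\sim N(0,\Sigma)}F(y)$ in $\Sigma$ is $\frac12\E\nabla^2F$. Hence
$$\|\Psi_\ell(\Sigma)-\Psi_\ell(\Sigma')\|\le O(1)(1+\|\Sigma\|+\|\Sigma'\|)^{O(1)}\|\Sigma-\Sigma'\| .$$
H\"older's inequality completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moments}}

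Consider the following polynomials in $x$, which we call \emph{terms}.
\begin{center}
\begin{tabular}{lll}
term $f_s$ & degree $d_s$ & coefficient $\Gamma_s$\\\hline
$\inner{a,U_Lx}$ & 1 & $A_L$\\
$\inner{b_\ell,H_3(U_\ell x)}$ & 3 & $\gamma_\ell$\\
$\inner{b_\ell,H_5(U_\ell x)}$ & 5 & $\gamma'_\ell$\\
$\inner{b_\ell,H_2(U_\ell x)\circ V_{\ell,k}H_3(U_kx)}$, \ $1\le k<\ell$ & 5 & $\sqrt3\gamma_k\gamma_\ell/A_L$
\end{tabular}
\end{center}
By \eqref{eq:top}, $\sqrt n\sum_{d_s=j}\Gamma_sM_j(f_s)=T_j^*$ for $j=3,5$.

Each term is the inner product of $a$ with a stream at layer $L$. The \emph{linear} stream is $U_\ell x$. Every other stream is created at one layer $\ell$ and is afterwards only multiplied by the weights. It is created as $H_3(y)$, $H_5(y)$ or $H_2(y)\tilde y$. Here $y$ is the preactivation of the linear stream, and $\tilde y$ is the preactivation of the cubic stream created at layer $k$.

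Let $x,x'$ have correlation $\rho\in(0,1)$. Apply Lemma~\ref{lem:streams} to all these streams and to the true stream $g_\ell$, at both inputs. Averaging over $a$ turns a product of two outputs into the normalized inner product of their streams. We claim that, up to $O(n^{-1/2})$ uniformly in $\rho$, and with expectation over the weights too,
\begin{equation}\label{eq:corr}
\E f_s(x)f_{s'}(x')=\mathbf 1_{s=s'}\rho^{d_s},\qquad \E f(x)f_s(x')=\Gamma_s\rho^{d_s},\qquad \E f(x)f(x')=\kappa(\rho).
\end{equation}
Here $\kappa=\kappa_L\circ\dots\circ\kappa_1$ is the composition of the series $\kappa_\ell(t)=\alpha_\ell^2t+\beta_\ell^2t^3+\delta_\ell^2t^5+\cdots$.

To see this, follow the limiting covariances $\Sigma_\ell$, in which every stream has variance 1 once it is created.

\emph{Two terms.} At its creation a stream is a Hermite polynomial of degree at least 3 in the Gaussian preactivations of that layer. It is therefore uncorrelated with every stream that passes that layer linearly. In particular $y$ and $\tilde y$ are independent, at equal or different inputs, and cubic streams created at different layers are uncorrelated. Two streams created at the same layer are then uncorrelated unless they belong to the same term. In that case their correlation is $\rho^3$, $\rho^5$ or $\rho^2\cdot\rho^3$. This gives the first identity.

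\emph{The network and a term.} When a stream passes layer $\ell$ linearly, its correlation with the true stream is multiplied by $\alpha_\ell$. So the true preactivation $z$ at layer $\ell$ has correlation $t_1=A_{\ell-1}\rho$ with $y$, and correlation $t_3=\gamma_k(A_{\ell-1}/A_L)\rho^3$ with $\tilde y$. Gaussian integration by parts gives
$$
\E\phi_\ell(z)H_3(y)=\beta_\ell t_1^3,\qquad \E\phi_\ell(z)H_5(y)=\delta_\ell t_1^5,\qquad \E\phi_\ell(z)H_2(y)\tilde y=\sqrt3\beta_\ell t_1^2t_3 .
$$
The remaining layers multiply these by $A_L/A_\ell$. This gives the second identity.

\emph{The network with itself.} Layer $\ell$ maps a correlation $t$ to $\kappa_\ell(t)$, which gives the third identity.

The series $\kappa$ is odd, and its coefficients are nonnegative with sum 1. Applying $\kappa_\ell$ to a series changes its first three coefficients by
$$
(e_1,e_3,e_5)\ \mapsto\ (\alpha_\ell^2e_1,\ \ \alpha_\ell^2e_3+\beta_\ell^2e_1^3,\ \ \alpha_\ell^2e_5+3\beta_\ell^2e_1^2e_3+\delta_\ell^2e_1^5).
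$$
Before layer $\ell$ we have $e_1=A_{\ell-1}^2$ and $e_3=(A_{\ell-1}/A_L)^2\sum_{k<\ell}\gamma_k^2$. Unrolling the recursion shows that the coefficient of $\rho^j$ in $\kappa$ is $\sum_{d_s=j}\Gamma_s^2$ for $j=1,3,5$.

Now fix $j\in\{3,5\}$ and let $D=f-\sum_{d_s\le j}\Gamma_sf_s$. By \eqref{eq:stab} and \eqref{eq:corr},
$$
\rho^j\,\E\|M_j(D)\|_F^2\le\E D(x)D(x')=\kappa(\rho)-\sum_{d_s\le j}\Gamma_s^2\rho^{d_s}+O(n^{-1/2})\le\rho^{j+2}+O(n^{-1/2}).
$$
Taking $\rho=n^{-1/(2j+4)}$ gives $\E\|M_j(D)\|_F^2=O(n^{-1/(j+2)})$. Terms of degree less than $j$ have $M_j=0$, so $\sqrt nM_j(D)=T_j-T_j^*$. \qed

\subsection{Proof of Lemma~\ref{lem:grad}}

Let $J(x)=\partial g_L/\partial z_\ell$, $V=V_{L,\ell}$ and $A=A_L/A_{\ell-1}$. Then $r_\ell=J(x)^Ta$ and $b_\ell=V^Ta$. Let $x,x'$ be independent and let $w\sim N(0,I_{n_\ell})$. Averaging over $a$, the quantity in the lemma is
$$
\E\|\E_xJ(x)-AV\|_F^2/n_L=\E\inner{(J(x)-AV)w,\ (J(x')-AV)w}/n_L .
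$$
Apply Lemma~\ref{lem:streams} to the two true streams and to three streams created from $w$ at layer $\ell$. These end as $J(x)w$, $J(x')w$ and $Vw$. At each layer $k\ge\ell$ they are multiplied entrywise by $\phi_k'(z_k(x))$, $\phi_k'(z_k(x'))$ and $1$ respectively.

In the limit the two true preactivations are independent, because $\kappa_k(0)=0$. The three new streams stay uncorrelated with the true ones, because they are linear in centered Gaussians independent of the true preactivations. Since $\E\phi_k'(\xi)=\alpha_k$, the limiting normalized inner product of $J(x)w$ and $J(x')w$ is $A^2$. That of either one with $Vw$ is $A$, and that of $Vw$ with itself is 1. The limit of the display is $A^2-2A^2+A^2=0$. \qed

\subsection{Proof of Lemma~\ref{lem:geom}}

We use the standard facts in Appendix~\ref{app:tools}. Part (a) follows from the norm bounds for Gaussian matrices and vectors.

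(b) Let $p=(\ell,i)$ and let $w$ be row $i$ of $W_\ell$, so that $u_p=U_{\ell-1}^Tw$. If $q\ne p$ lies in a layer $k\le\ell$, then $G_{pq}=\inner{w,U_{\ell-1}u_q}$, and $w$ is independent of the second vector. So $G_{pq}=\tO(n^{-1/2})$. The entries of $V_{\ell,k}$ are bounded in the same way. Also $G_{pp}=\|U_{\ell-1}\|_F^2/n_{\ell-1}\pm\tO(n^{-1/2})$, which is $1\pm\tO(n^{-1/2})$ by induction on $\ell$.

(c) Given $b_{\ell+1}$, the entries of $b_\ell=W_{\ell+1}^Tb_{\ell+1}$ are independent $N(0,\|b_{\ell+1}\|^2/n_\ell)$. Starting from $b_L=a$, all the norms $\|b_\ell\|$ are $1\pm o(1)$. The claims follow from Gaussian tails and from Chernoff bounds at dyadic values of $t$.

(d) We show by induction on $\ell$ that, up to $\tO(n^{-1/2})$,
$$\|U_ku_p\|^2=n_k\sum_{j=0}^{\min(k,\ell)}1/n_j\qquad(0\le k\le L).$$
For $k<\ell$, the left side is a quadratic form in $w$ with mean $\|U_kU_{\ell-1}^T\|_F^2/n_{\ell-1}$. This mean is 1 if $\ell=1$. Otherwise it is the average of $\|U_ku_q\|^2$ over the units $q$ of layer $\ell-1$, and the induction hypothesis applies.

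For $k=\ell$, coordinate $i$ of $U_\ell u_p$ is $G_{pp}$. The other rows of $W_\ell$ are independent of $U_{\ell-1}u_p$, and contribute $(n_\ell/n_{\ell-1})\|U_{\ell-1}u_p\|^2$ up to the allowed error.

For $k>\ell$, the matrix $W_k$ is independent of $U_{k-1}u_p$ and multiplies its squared norm by $n_k/n_{k-1}$, up to the allowed error.

Summing over $k\ge1$ gives $\tau_\ell$. Finally $\tau_\ell-\tau_{\ell-1}=\sum_{k\ge\ell}n_k/n_\ell\ge1$. \qed

\section{Omitted Proofs in Section~\ref{sec:decomp}}\label{app:decomp}

In this appendix $U$ has the unit columns $u_p$ of Theorem~\ref{thm:decomp}, and $G=U^TU$. Taking a trace shows $m\le Bn$. Let $T^*=\sum_p\lambda_pu_p^{\otimes3}$. By \eqref{eq:frame}, $T^*\in\mathcal C(B\log n)$ and $\sum_pv_p^{\otimes3}\in\mathcal C(B)$. So after Step 1 we still have $\|T-T^*\|_F^2\le\theta^8n$.

\subsection{Proof of Lemma~\ref{lem:flat}}

Let $M^*$ be the matrix built from $T^*$ in the way $M$ is built from $T$. The entries of $M$ are those of the $n^2\times n^2$ Gram matrix of the unfolding, rearranged. Both unfoldings have norm $\tO(1)$, so $\|M-M^*\|_F^2=\tO(\theta^8n)$. As in \cite{GM15},
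$$
M^*=\sum_{p,q}\lambda_p\lambda_qG_{pq}(u_p\otimes u_q)(u_p\otimes u_q)^T .
$$
The terms with $p\ne q$ sum to a matrix of norm at most $\theta^4\log^2n\,\|U\otimes U\|^2=\tO(\theta^4)$. The terms with $p=q$ map $u_p^{\otimes2}$ to
$$\lambda_p^2u_p^{\otimes2}+\sum_{q\ne p}\lambda_q^2G_{pq}^2u_q^{\otimes2}.$$
The last sum has norm $\tO(\theta^4)$, by \eqref{eq:frame} and $\sum_{q\neq p}G_{pq}^4\le\theta^8B$. Using \eqref{eq:frame} again for $M-M^*$, we get
$$
\sum_p\|Mu_p^{\otimes2}-\lambda_p^2u_p^{\otimes2}\|^2=\tO(\theta^8n).
$$

The function $\psi$ is bounded by $\theta^{-1}$ and is $\theta^{-3}$-Lipschitz. By the spectral theorem, $\|\psi(M)y-\psi(t)y\|\le\theta^{-3}\|My-ty\|$ for all $y$ and $t$. Therefore
$$
\Big\|\psi(M)T-\sum_p\lambda_p\psi(\lambda_p^2)u_p^{\otimes3}\Big\|_F^2=\tO(\theta^{-6}\theta^8n)+O(\theta^{-2}\theta^8n)=O(\theta n).
$$
The coefficient $\lambda_p\psi(\lambda_p^2)$ is the sign of $\lambda_p$ when $|\lambda_p|\ge\theta$. The other indices number at most $B\theta n$, and their coefficients are within 1 of that sign. By \eqref{eq:frame} they contribute $O(\theta n)$ to the squared error. Projecting onto $\mathcal C(B)$ does not increase the error. \qed

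\subsection{Proof of Lemma~\ref{lem:round}}

We have $\sum_p\|E'(v_p)\|_F^2\le B\|E'\|_F^2=O(\theta n)$. So $O(\theta n/\eta^2)=O(\eta^2n)$ indices are not good.

Let $p$ be good and write $v=v_p$. The other components contribute at most $B\theta^4$ to $Z(v)$ in spectral norm, so
\begin{equation}\label{eq:slice}
\|Z(v)-vv^T\|\le2\eta .
\end{equation}

Write $g=\xi v+g^\perp$. The matrix $Z(g^\perp)$ is a Gaussian series with variance at most $\|\sum_lZ(e_l)^2\|\le B^2$. With probability at least $1/2$ its norm is at most $C_1B\sqrt{\log n}$, for an absolute constant $C_1$. Independently, $\xi\ge C_2B^2\sqrt{\log n}$ with probability $n^{-O(B^4)}$. In that case
$$\|Z(g)/\xi-vv^T\|\le2\eta+C_1/(C_2B).$$
Given any absolute constant $C_0$, we can choose $C_2$ so that the top eigenvector is then within $1/(2C_0B)$ of $\pm v$.

If a unit vector $x$ is at distance $d$ from $\pm v$, then expanding $Z(x,x,\cdot)$ around $\pm v$ and using \eqref{eq:slice} gives $Z(x,x,\cdot)=v+O(\eta+Bd^2)$ with an absolute constant. So the next iterate is within $C_0(\eta+Bd^2)$ of $v$, for an absolute $C_0$. For $d\le1/(2C_0B)$ this is at most $C_0\eta+d/2$.

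After $\lceil\log_2n\rceil$ steps the distance is $O(\eta)$. Then $\|Z(x)-xx^T\|=O(\eta)\le\zeta$, so $x$ is accepted. Repetition and a union bound over $p$ finish the proof. \qed

\subsection{Proof of Theorem~\ref{thm:decomp}}

Let each of $x,x'$ be an accepted vector or a good $v_p$. By symmetry of $Z$, the vector $Z(x,x',\cdot)$ is within $\zeta$ of both $\inner{x,x'}x$ and $\inner{x,x'}x'$. So $|\inner{x,x'}|\cdot\|x-x'\|\le2\zeta$. It follows that
$$
\|x-x'\|\le4\zeta\ \text{ if }\inner{x,x'}>1/2,\qquad |\inner{x,x'}|\le2\zeta\ \text{ otherwise.}
$$
By Lemma~\ref{lem:round} and the maximality of $X$, each good $v_p$ is within $4\zeta$ of exactly one member of $X$. Call these members \emph{genuine}. Every other $x\in X$ is \emph{false}, and has $|\inner{x,v_p}|\le2\zeta$ for all good $p$.

Setting $\omega_x=1$, $y_x=v_p$ on the genuine vectors and $\omega_x=0$, $y_x=0$ elsewhere is feasible in Step 5. So the optimum is at least the number of genuine vectors.

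Take an optimal solution and put $\bar y_x=y_x/\omega_x$ when $\omega_x>0$, so $\|\bar y_x-x\|\le4\zeta$. Let $\bar E=Z-\sum_{p\text{ good}}v_p^{\otimes3}$. Lemmas~\ref{lem:flat} and~\ref{lem:round} and \eqref{eq:frame} give $\|\bar E\|_F^2=O(\eta^2n)$. For a false $x$ we have
$$Z(\bar y_x,\bar y_x,\bar y_x)\ge1-O(\zeta),\qquad \sum_{p\text{ good}}|\inner{\bar y_x,v_p}|^3=O(\zeta).$$
Hence $\inner{\bar E,\bar y_x^{\otimes3}}\ge1/2$. Applying \eqref{eq:frame} to the vectors $\sqrt{\omega_x}\,\bar y_x$ gives
$$
\frac14\sum_{x\text{ false}}\omega_x\le\sum_x\omega_x\inner{\bar E,\bar y_x^{\otimes3}}^2\le2B\|\bar E\|_F^2=O(\eta^2n).
$$
By optimality, $\sum_{x\text{ genuine}}(1-\omega_x)=O(\eta^2n)$ as well.

So the list in Step 6 contains $O(\eta^2n)$ false vectors and misses $O(\eta^2n)$ components. Truncation or padding changes $O(\eta^2n)$ entries. Every remaining vector is within $8\zeta$ of its own $v_p$. This proves the bound on $\sum_p\|\hat u_p-v_p\|^2$. The frame bound $2B$ follows from $\omega_x\ge1/2$.

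For the weights, $T\in\mathcal C(B\log n)$ gives $|\hat\lambda_p|=\tO(1)$ and $|\hat\lambda_p-T(v_p,v_p,v_p)|=\tO(\|\hat u_p-v_p\|)$. Also $T^*(v_p,v_p,v_p)=|\lambda_p|\pm\tO(\theta^4)$. Finally $\sum_p\inner{T-T^*,v_p^{\otimes3}}^2\le B\theta^8n$. \qed

\section{Omitted Proofs in Section~\ref{sec:learn}}\label{app:learn}

We work on the event of Lemma~\ref{lem:geom}. By Lemma~\ref{lem:grad} and Markov's inequality, with probability $1-O(n^{-1/4})$ we also have
\begin{equation}\label{eq:meangrad}
\|\E_xr_\ell-(A_L/A_{\ell-1})b_\ell\|\le n^{-1/8}\qquad\text{for all }\ell .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:weights}}

\paragraph{Moments} The function $f$ is odd and $O(1)$-Lipschitz, so $\E_xf^4=O(1)$. Hence $\E_x[f^2\|\mathrm{He}_j(x)\|_F^2]=O(n^j)$, and the same holds with noisy labels. With $n^6$ examples the expected squared sampling error in $\hat T_3$ and $\hat T_5$ is $O(1)$. By Theorem~\ref{thm:moments} and Markov's inequality, with probability $1-O(n^{-1/20})$,
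$$
\|\hat T_j-T_j^*\|_F^2\le\theta^8n\qquad(j=3,5).
$$
Since $\E_x[f(x)x]=\E_x\nabla f=W_1^T\E_xr_1$, equation \eqref{eq:meangrad} gives $\|\hat b_0-b_0\|=O(n^{-1/8})$, except with probability $O(1/n)$.

\paragraph{Units} Changing the sign of unit $p$ negates $u_p$ and $\lambda_p$. It preserves $f$, $T_3^*$, $T_5^*$ and all the bounds above. So we may assume $\lambda_p\ge0$.

By Lemma~\ref{lem:geom}, Theorem~\ref{thm:decomp} applies to the vectors $u_p/\|u_p\|$ with weights $\lambda_p\|u_p\|^3$. Since $\|u_p\|=1\pm\tO(n^{-1/2})$, the matrix $\hat U$ with columns $\hat u_p$ satisfies
\begin{equation}\label{eq:units}
\|\hat U\|=O(1),\qquad \|\hat U-U\|_F=\tO(\eta\sqrt n),\qquad \|\hat\lambda-\lambda\|=\tO(\eta\sqrt n).
\end{equation}

\paragraph{Layers} Let $C=UU^T$ and $\hat C=\hat U\hat U^T$, so $\|\hat C-C\|_F=\tO(\eta\sqrt n)$. The score used in Step 3 is $\hat u_p^T\hat C\hat u_p$. It differs from $u_p^TCu_p=\sum_qG_{pq}^2$ by at most
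$$O(\|\hat u_p-u_p\|)+|u_p^T(\hat C-C)u_p| .$$
By \eqref{eq:frame}, the squares of these differences sum to $\tO(\eta^2n)$. By Lemma~\ref{lem:geom}(d), all but $\tO(\eta^2n)$ scores are within $1/3$ of the correct $\tau_\ell$. Those units are sorted in the order of their layers. So Step 3 assigns only $\tO(\eta^2n)$ units to a wrong layer.

Match the misplaced estimates arbitrarily with the unmatched units of the layers they were assigned to. Each adds $\tO(1)$ to the squared errors. So \eqref{eq:units} now holds for a matching that respects layers. In particular $\|\hat b_\ell-b_\ell\|=\tO(\eta)$ for all $\ell\ge0$, which includes $\hat a=\hat b_L$.

\paragraph{Connections} View $T_5^*$ and $\hat T_5$ as $n^2\times n^3$ matrices, and put
$$R=(U^{\odot2})^TT_5^*U^{\odot3},\qquad \hat R=(\hat U^{\odot2})^T\hat T_5\hat U^{\odot3}.$$
By Lemma~\ref{lem:geom}, $\|S\|=\tO(1)$ and all entries of $S$ are $\tO(n^{-1/2})$.

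We first check that $\|T_5^*\|=\tO(1)$. The $\nu$ part is bounded by \eqref{eq:frame}. Up to permuting tensor factors, the ten products in $[u_p^2u_q^3]$ give three kinds of matrices:
$$
U^{\odot2}S(U^{\odot3})^T,\qquad \sum_{p,q}S_{pq}(u_p\otimes u_q)(u_p\otimes u_q^{\otimes2})^T,\qquad \sum_qu_q^{\otimes2}\Big(u_q\otimes\sum_pS_{pq}u_p^{\otimes2}\Big)^T .
$$
Each has norm $\tO(1)$ by \eqref{eq:frame}. Hence
$$
\|\hat R-R\|_F\le O(\|\hat T_5-T_5^*\|_F)+\tO(\|\hat U-U\|_F)=\tO(\eta\sqrt n).
$$

Next we compare $R$ with $S$. Let $G^{\circ k}$ denote the entrywise power. Then
\begin{align*}
R_{pq}=(G^{\circ2}SG^{\circ3})_{pq}&+6\sum_{s,t}S_{st}G_{ps}G_{qs}G_{pt}G_{qt}^2\\
&+3\sum_{s,t}S_{st}G_{qs}^2G_{pt}^2G_{qt}+\sum_s\nu_sG_{ps}^2G_{qs}^3 .
\end{align*}
Let $p\ne q$. The rows of $G$ have norm $O(1)$ and its off-diagonal entries are $\tO(n^{-1/2})$. So $\sum_s|G_{ps}G_{qs}|$ and $\sum_sG_{qs}^2$ are $O(1)$, while $\sum_t|G_{pt}|G_{qt}^2$ and $\sum_tG_{pt}^2|G_{qt}|$ are $\tO(n^{-1/2})$. The two double sums are therefore $\tO(1/n)$. The last sum is also $\tO(1/n)$, as one sees by separating $s=q$.

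Moreover $\|G^{\circ2}-I\|_F$ and $\|G^{\circ3}-I\|_F$ are $\tO(1)$, so $\|G^{\circ2}SG^{\circ3}-S\|_F=\tO(1)$. Thus the off-diagonal part of $R-S$ has Frobenius norm $\tO(1)$. Restricting to one block, for $\ell\ge2$,
\begin{equation}\label{eq:block}
\|\hat R_\ell-c_\ell\diag(\lambda^{(\ell)})W_\ell\|_F=\tO(\eta\sqrt n).
\end{equation}

\paragraph{Step 5} The rows of any matrix of norm $O(1)$ have norm $O(1)$. So replacing $\lambda$ by $\hat\lambda$ in a product $\diag(\lambda^{(\ell)})W$ with $\|W\|=O(1)$ changes it by $\tO(\eta\sqrt n)$ in Frobenius norm. Together with \eqref{eq:units}, \eqref{eq:block}, $U_1=W_1$ and $W_\ell^Tb_\ell=b_{\ell-1}$, this shows that the true $W_\ell$ is feasible.

Any feasible $\hat W_\ell$ has $\|\Delta_\ell\|=O(1)$ and $\|\Delta_\ell^Tb_\ell\|=O(\epsilon)$. For $\ell=1$ it has $\|\Delta_1\|_F=O(\epsilon\sqrt n)$. For $\ell\ge2$ it has $\|\diag(\lambda^{(\ell)})\Delta_\ell\|_F=O(\epsilon\sqrt n)$. The rows with $\lambda_p\ge\epsilon^{1/2}$ therefore contribute $O(\epsilon n)$ to $\|\Delta_\ell\|_F^2$. By Lemma~\ref{lem:geom}(c) there are $O(\epsilon^{1/2}n)$ other rows, and each contributes $O(1)$. \qed

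\subsection{Proof of Lemma~\ref{lem:predict}}

We compare the gradients of the two networks. Let $s_\ell=\partial f/\partial g_\ell$, so that
$$
s_L=a,\qquad r_\ell=\phi_\ell'(z_\ell)\circ s_\ell,\qquad s_{\ell-1}=W_\ell^Tr_\ell,\qquad s_0=\nabla f .
$$
Hats denote the same quantities for $\hat f$.

\paragraph{Two covariance bounds} The map $x\mapsto g_\ell$ is odd and $O(1)$-Lipschitz. By the Poincar\'e inequality, $\|\E_xg_\ell g_\ell^T\|=O(1)$.

Given $x$ and the matrices $W_k$, the vector $s_\ell$ is the image of $a$ under a matrix of norm $O(1)$. Its coordinates are therefore Gaussian with variance $O(1/n)$. By Markov's inequality, with high probability over the network,
\begin{equation}\label{eq:deloc}
\Pr_x\big[\max_\ell\|s_\ell\|_\infty>n^{-1/2}\log n\big]\le n^{-10}.
\end{equation}
Also $\|s_\ell\|=O(1)$ for all $x$. The Jacobian of $r_\ell$ in $x$ is
$$
\nabla r_\ell=\diag(\phi_\ell''(z_\ell)\circ s_\ell)\,\nabla z_\ell+\diag(\phi_\ell'(z_\ell))\,W_{\ell+1}^T\nabla r_{\ell+1},
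$$
where the last term is absent for $\ell=L$. So $\|\nabla r_\ell\|=O(\max_k\|s_k\|_\infty)$. The Poincar\'e inequality and \eqref{eq:deloc} give $\|\mathrm{Cov}_x(r_\ell)\|=\tO(1/n)$.

\paragraph{Forward pass} We have
$$\hat z_\ell-z_\ell=\hat W_\ell(\hat g_{\ell-1}-g_{\ell-1})+\Delta_\ell g_{\ell-1},\qquad \E_x\|\Delta_\ell g_{\ell-1}\|^2=O(\|\Delta_\ell\|_F^2).$$
By induction on $\ell$, $\E_x\|\hat z_\ell-z_\ell\|^2=O(\epsilon^{1/2}n)$.

\paragraph{Backward pass} We show $\E_x\|\hat s_\ell-s_\ell\|^2=\tO(\epsilon^{1/2})$ by downward induction. It holds for $\ell=L$. Next,
$$
\hat r_\ell-r_\ell=\phi_\ell'(\hat z_\ell)\circ(\hat s_\ell-s_\ell)+\big(\phi_\ell'(\hat z_\ell)-\phi_\ell'(z_\ell)\big)\circ s_\ell .
$$
Since $\phi'_\ell$ is bounded and Lipschitz, \eqref{eq:deloc} and the forward bound show that the second term has mean square $\tO(\epsilon^{1/2})$. So does the first, by the induction hypothesis.

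Finally, $\hat s_{\ell-1}-s_{\ell-1}=\hat W_\ell^T(\hat r_\ell-r_\ell)+\Delta_\ell^Tr_\ell$. By \eqref{eq:close} and \eqref{eq:meangrad},
$$
\E_x\|\Delta_\ell^Tr_\ell\|^2\le\|\Delta_\ell^T\E_xr_\ell\|^2+\|\mathrm{Cov}_x(r_\ell)\|\,\|\Delta_\ell\|_F^2=O(\epsilon^2+n^{-1/4})+\tO(\epsilon^{1/2}).
$$
This completes the induction.

The function $\hat f-f$ is odd, so it has mean zero. One more application of the Poincar\'e inequality gives $\E_x(\hat f-f)^2\le\E_x\|\hat s_0-s_0\|^2=\tO(\epsilon^{1/2})$. \qed

\section{Concentration Inequalities}\label{app:tools}

We used the following standard facts.

\begin{theorem}[Gaussian vectors and matrices, \cite{Ver18}]
Let $w\sim N(0,I_k/k)$ with $k=\Theta(n)$. For a fixed vector $y$ and a fixed matrix $Q$, with high probability
$$|\inner{w,y}|=\tO(n^{-1/2})\|y\|,\qquad |w^TQw-\mathrm{tr}(Q)/k|=\tO(n^{-1/2})\|Q\| .$$
A matrix with $O(n)$ independent rows distributed as $w$ has norm $O(1)$ with high probability.
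\end{theorem}

\begin{theorem}[Gaussian series, \cite{Tro12}]
For symmetric $n\times n$ matrices $Q_l$ and independent standard Gaussians $\xi_l$,
$$\Pr\Big[\Big\|\sum_l\xi_lQ_l\Big\|\ge t\Big]\le2n\exp\Big(-\frac{t^2}{2\|\sum_lQ_l^2\|}\Big).$$
\end{theorem}

\begin{theorem}[Gaussian Poincar\'e inequality and concentration, \cite{BLM13}]
For $x\sim N(0,I)$ and a continuously differentiable $F$, we have $\mathrm{Var}\,F(x)\le\E\|\nabla F(x)\|^2$. If $F$ is $\Lambda$-Lipschitz, then $\Pr[|F-\E F|\ge t]\le2e^{-t^2/(2\Lambda^2)}$.
\end{theorem}

\end{document}
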